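\documentclass[12pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}
\usepackage[all]{xy}

\newcommand{\BC}{{\mathbb C}} \newcommand{\BF}{{\mathbb F}}
\newcommand{\BQ}{{\mathbb Q}} \newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CA}{{\mathcal A}} \newcommand{\CB}{{\mathcal B}}
\newcommand{\CH}{{\mathcal H}} \newcommand{\CO}{{\mathcal O}}
\newcommand{\fc}{{\mathfrak c}} \newcommand{\fl}{{\mathfrak l}}
\newcommand{\fp}{{\mathfrak p}} \newcommand{\fq}{{\mathfrak q}}
\newcommand{\ab}{{\mathrm{ab}}} \newcommand{\N}{{\mathrm{N}}}
\DeclareMathOperator{\diag}{diag} \DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}     \DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}     \DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}   \DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ord}{ord}   \DeclareMathOperator{\rk}{rank}
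\DeclareMathOperator{\Res}{Res}   \DeclareMathOperator{\res}{res}
\newcommand{\wh}{\widehat} \newcommand{\ov}{\overline}
\newcommand{\ra}{\rightarrow}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Gaussian primes which are cube sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Gaussian prime congruent to $1+i$ modulo $9$ is a sum of two cubes in $\BQ(i)$. A similar result holds in every imaginary quadratic field in which $3$ is inert and does not divide the class number. The elliptic curves concerned do not descend to $\BQ$, even up to isogeny. We show that they have analytic and algebraic rank one and finite Shafarevich-Tate group. The solutions come from Heegner points on a Shimura curve over a totally real cubic field which varies with the prime. The same change of base field gives a Gross-Zagier-Kolyvagin theorem for a class of cubic twists over CM fields.
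\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $F$ be a number field. We say that $n\in F^\times$ is a cube sum in $F$ if $n=x^3+y^3$ for some $x,y\in F^\times$. This happens as soon as the elliptic curve
\[E_n:\ x^3+y^3=nz^3\]
has positive rank over $F$. By the Birch and Swinnerton-Dyer (B-SD) conjecture, it should happen whenever $E_n$ has root number $-1$ over $F$.

Over $\BQ$ much of this is now known. Satg\'e \cite{Satge87} treated numbers of the form $2p$ and $2p^2$ by Heegner's method, and Cai, Shu and Tian \cite{CST17} extended this to integers with many prime factors. Shu, Song and Yin \cite{SSY}, whose paper is our starting point, and then Shu and Yin \cite{SY}, treated $3p$ and $3p^2$ for $p\equiv 2,5\bmod 9$. Sylvester's conjecture on the primes $p\equiv 4,7,8\bmod 9$ was settled by Yin and by Burungale and Tian, after work of Elkies and of Dasgupta and Voight \cite{DV}; see \cite{BT26}. A Selmer converse theorem for all elliptic curves over $\BQ$ has been announced in \cite{OAI}.

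All these results rest on the uniformization of $E_n$ by a modular curve. Over an imaginary quadratic field there is no such uniformization, and the general constructions of points which have been proposed there are conjectural \cite{Trif}. In this paper we prove a theorem of Sylvester's type over such fields.

\begin{thm}\label{main}
Every Gaussian prime $\pi\equiv 1+i\bmod 9$ is a cube sum in $\BQ(i)$. So is the square of every Gaussian prime $\pi\equiv 4+4i\bmod 9$.
\end{thm}

This is deduced from the following more precise result.

\begin{thm}\label{general}
Let $F$ be an imaginary quadratic field in which $3$ is inert and whose class number is prime to $3$. Let $p\equiv 2,5\bmod 9$ be a prime which splits in $F$ as $\fp\ov{\fp}$. Let $n$ be a generator of a power of $\fp$ such that
\begin{equation}\label{hyp}
n\ov{n}\equiv \pm 2\bmod 9\quad\text{and}\quad n/\ov{n}\ \text{is a cube in}\ F\otimes\BQ_3.
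\end{equation}
Then
\[\ord_{s=1}L(s,E_n/F)=\rk E_n(F)=1,\]
and $\Sha(E_n/F)$ is finite. In particular $n$ is a cube sum in $F$.
\end{thm}

The condition on the class number holds for at least half of the imaginary quadratic fields in which $3$ is inert \cite{NH}. In each such field the theorem applies to a positive proportion of the primes: it applies to every prime element congruent to $4\zeta$ modulo $9$, where $\zeta$ has order $8$ in $(\CO_F/9)^\times$. The curve $E_n$ has bad reduction at $\fp$ and good reduction at $\ov{\fp}$, so it is not isogenous over $F$ to its conjugate. To our knowledge, it was not known for any imaginary quadratic field that a positive proportion of the primes, ordered by norm, are cube sums.

Put $\omega=\frac{-1+\sqrt{-3}}{2}$ and $K=\BQ(\omega)$. The first step of the proof moves the problem to a totally real field. Put
\[a=n\ov{n},\qquad \beta=n/\ov{n},\qquad \gamma=\sqrt[3]{\beta},\qquad L=\BQ(\gamma+\gamma^{-1}).\]
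Since $|\beta|=1$, the cubic field $L$ is totally real. In Proposition \ref{transfer} we show that
\[L(s,E_{a^2}/L)=L(s,E_{a^2}/\BQ)\cdot L(s,E_n/F),\]
and that the Mordell-Weil groups decompose in the same way. This step works over CM fields, and by itself it gives the following case of the B-SD conjecture.

\begin{thm}\label{GZK-CM}
Let $F$ be a CM field not containing $\omega$, whose maximal totally real subfield $F_0$ has odd degree. Let $n\in F^\times$ be such that $n/\ov{n}$ is not a cube, and put $a=n\ov{n}$. Suppose that $L(1,E'/F_0)\neq 0$, where $E'$ is either $E_{a^2}$ or its quadratic twist by $F/F_0$. If $\ord_{s=1}L(s,E_n/F)\leq 1$, then
\[\rk E_n(F)=\ord_{s=1}L(s,E_n/F),\]
and $\Sha(E_n/F)$ is finite.
\end{thm}

The second step shows that a Heegner point over $L$ has infinite order. The field $L$ and the Shimura curve vary with $p$, and there are no cusps, $\eta$-quotients or explicit equations to compute with. Under the hypotheses of Theorem \ref{general} we have $3\CO_L=\fl_1\fl_2^2$, with both residue fields equal to $\BF_3$. The cubic character of $\SL_2(\BF_3)$, taken at $\fl_1$ and then at $\fl_2$, gives a tower of cyclic cubic covers of Shimura curves
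\[X''\ra X'\ra X,\]
and $E_a$ is a quotient of the Jacobian of $X'$. We prove that $X$ has no Eisenstein cohomology modulo $3$ (Proposition \ref{vanishing}). A count of elliptic points then forces the pull-back of the isogeny $[\sqrt{-3}]$ of $E_a$ to be the congruence cover $X''\ra X'$ (Proposition \ref{cover}). Hence Shimura's reciprocity law describes the Galois action on a $\sqrt{-3}$-division point of a Heegner point. We find a Galois element which moves this division point but fixes every torsion point of $E_a$ (Theorem \ref{nontrivial}). The Gross-Zagier formula of Yuan, Zhang and Zhang then gives the analytic rank.

Several of the ideas have precedents. The use of modular automorphisms acting by translations goes back to Heegner and, for cube sums, to \cite{Satge87,CST17}. Division by $\sqrt{-3}$ before taking a trace is used in \cite{BT26}. The study of congruence covers through the Eisenstein ideal is due to Mazur \cite{Mazur}. A different coincidence of induced representations was used by Darmon, Rotger and Zhao \cite{DRZ} to construct points on quadratic twists of $\BQ$-curves.

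We do not reach all the Gaussian primes of root number $-1$. Up to units, Theorem \ref{main} covers $1/18$ of the Gaussian primes and the squares of another $1/18$. If $n/\ov{n}$ is not a $3$-adic cube, then $L$ has only one prime above $3$ and the cover $X''$ is not available. If both curves $E'$ in Theorem \ref{GZK-CM} have vanishing central value, then the analytic rank over $L$ is at least two.

For a field $k$ we write $G_k$ for its absolute Galois group, and for a number field $k$ we write $\wh{k}$ for its finite adeles. Put $M=L(\omega)$. The fields we use are related as follows:
\[\xymatrix{&F(\omega,\gamma)\ar@{-}[dl]_{3}\ar@{-}[dr]^{2}&\\
F(\omega)\ar@{-}[d]_{2}\ar@{-}[dr]^{2}&&M\ar@{-}[dl]_{3}\ar@{-}[d]^{2}\\
F\ar@{-}[dr]_{2}&K\ar@{-}[d]^{2}&L\ar@{-}[dl]^{3}\\
&\BQ&}\]

\section{Shimura Curves}
\subsection{Passing to a Totally Real Cubic Field}
Let $F$ be a CM field not containing $\omega$, with maximal totally real subfield $F_0$. Let $n\in F^\times$, put $a=n\ov{n}$ and $\beta=n/\ov{n}$, and suppose that $\beta$ is not a cube in $F$. Choose a cube root $\gamma$ of $\beta$. The numbers $\theta_j=\omega^j\gamma+\omega^{-j}\gamma^{-1}$ are the roots of
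\begin{equation}\label{cubic}
T^3-3T-(\beta+\beta^{-1})\in F_0[T],
\end{equation}
which has discriminant $-27(\beta-\beta^{-1})^2$. Put $L=F_0(\theta_0)$.

\begin{prop}\label{transfer}
The field $L$ is a totally real cubic extension of $F_0$. If $E'$ is $E_{a^2}$ or its quadratic twist by $F/F_0$, then there is an isogeny over $F_0$
\[\Res_{L/F_0}E'\sim E'\times\Res_{F/F_0}E_n.\]
\end{prop}
\begin{proof}
All conjugates of $\gamma$ have absolute value $1$, so $L$ is totally real. The field $F(\omega)$ is quadratic over $F_0(\omega)$, and $\beta$ is not a cube in it. Hence $F(\omega,\gamma)$ is a Galois extension of $F_0(\omega)$ of degree $6$, whose automorphisms are given by $\gamma\mapsto\omega^j\gamma^{\pm1}$. Its Galois group is therefore the full permutation group of the $\theta_j$, and $[L:F_0]=3$.

For $c\neq 0$ let $\chi_c$ be the cubic Kummer character of $c$. Write $\Ind_L^{F_0}1=1\oplus\rho$. By what we have just seen,
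\[\rho|_{G_{F_0(\omega)}}\simeq\Ind_{F(\omega)}^{F_0(\omega)}\chi_\beta^{\pm1}.\]
Let $V(\cdot)$ denote the $\ell$-adic Tate module tensored with $\ov{\BQ}_\ell$, and let $\psi$ be one of the two characters of $G_K$ in $V(E_1)$. For a suitable embedding of $\mu_3$ in $\ov{\BQ}_\ell^\times$, we have $V(E_c/k)\simeq\Ind_{k(\omega)}^k(\psi\chi_c)$ whenever $\omega\notin k$ and $c\in k^\times$. Since $n^4=a^2\beta^2$, we get
\[\Ind_F^{F_0}V(E_n)\simeq\Ind_{F(\omega)}^{F_0}(\psi\chi_{a^2}\chi_\beta^2)
\simeq\Ind_{F_0(\omega)}^{F_0}(\psi\chi_{a^2}\otimes\rho)\simeq V(E_{a^2})\otimes\rho.\]
The left side is unchanged by the quadratic character of $F/F_0$, so it is isomorphic to $V(E')\otimes\rho$ for both choices of $E'$. Now apply the isogeny theorem of Faltings.
\end{proof}

From here until \S\ref{CMfields} we assume the hypotheses of Theorem \ref{general}, so that $F_0=\BQ$. Write $(n)=\fp^m$. As $p^3\equiv\pm1\bmod 9$, condition (\ref{hyp}) implies $3\nmid m$. In particular $\beta$ is not a cube in $F$.

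\begin{prop}\label{field}
\begin{itemize}
\item[1.] We have $3\CO_L=\fl_1\fl_2^2$, with $L_{\fl_1}=\BQ_3$ and $L_{\fl_2}=\BQ_3(\sqrt3)$. The prime $\fl_1$ is the only finite prime ramified in $M/L$, and $\fl_2$ is inert.
\item[2.] The ideal $a\CO_L$ is the cube of an ideal. Hence $E_a$ has good reduction over $L$ outside $3$.
\item[3.] The class number of $M$ is prime to $3$.
\end{itemize}
\end{prop}
\begin{proof}
By (\ref{hyp}), $\beta$ has a cube root in $F\otimes\BQ_3=\BQ_3(\sqrt{-1})$. Its norm is a cube root of unity in $\BQ_3$, hence is $1$. So (\ref{cubic}) has a root in $\BQ_3$. The discriminant lies in $3\BQ_3^{\times2}$, so the other two roots generate $\BQ_3(\sqrt3)$. This gives the first assertion.

The primes $\fp$ and $\ov{\fp}$ are inert in $F(\omega)$, and $\beta$ has valuation $\pm m$ at them. They are the only primes ramified in $F(\omega,\gamma)/F(\omega)$, because $\beta$ is a local cube at $3$. It follows that $p$ is totally ramified in $L$, which gives the second assertion.

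The $3$-class group of the biquadratic field $F(\omega)$ is the product of those of its quadratic subfields. It is trivial for $F$ and $K$, and also for the real quadratic subfield by Scholz's reflection theorem \cite[Theorem 10.10]{Wash}. So the class number $h$ of $F(\omega)$ is prime to $3$. By Chevalley's formula \cite[Chapter 13, Lemma 4.1]{Lang}, the number of ideal classes of $F(\omega,\gamma)$ fixed by its Galois group over $F(\omega)$ is
\[\frac{h\cdot 3^2}{3\cdot I},\]
where $I$ is the index, in the unit group of $F(\omega)$, of the units which are norms. Since $9\nmid p^2-1$, the unit $\omega$ is not a cube in $\BF_{p^2}$, so it is not a local norm at $\fp$. Thus $3\mid I$, and the number of fixed classes is prime to $3$. A group of order $3$ acting on a nontrivial abelian $3$-group has a nontrivial fixed point. Hence the class number of $F(\omega,\gamma)$ is prime to $3$, and so is that of its subfield $M$ of index $2$.
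\end{proof}

\subsection{The Shimura Curve and Two Cubic Covers}
Let $B$ be the quaternion algebra over $L$ which is ramified at two of the real places and nowhere else. Identify $B\otimes_L\wh{L}$ with $\Mat_2(\wh{L})$. Let $V\subset\GL_2(\wh{L})$ be an open subgroup which contains the center and is compact modulo the center. The Shimura curve $X_V$ is a smooth projective curve over $L$ with
\[X_V(\BC)=B^\times\backslash\CH^{\pm}\times\GL_2(\wh{L})/V.\]
We recall some standard facts; see \cite{Carayol} and \cite[Chapter 3]{YZZ}. Right translations and Hecke correspondences are defined over $L$. The determinant identifies the set of geometric components with $L_+^\times\backslash\wh{L}^\times/\det V$, on which $G_L$ acts through the reciprocity map. Fix an embedding $M\subset B$, and let $\tau\in\CH$ be the fixed point of $M^\times$. With a suitable normalization $t\mapsto\sigma_t$ of the Artin map of $M$, Shimura's reciprocity law reads
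\begin{equation}\label{reciprocity}
[\tau,g]^{\sigma_t}=[\tau,tg],\qquad t\in\wh{M}^\times.
\end{equation}
We write $J(X_V)$ for the Jacobian. Geometrically it is the product of the Jacobians of the components.

Put
\[U=\wh{L}^\times\cdot\{g\in\GL_2(\wh{\CO}_L):\ \det g\equiv1\bmod\fl_1\fl_2\}.\]
There is a homomorphism $\SL_2(\BF_3)\ra A_4\ra\BF_3$ which kills $-1$ and is nonzero on every nontrivial unipotent element. Composing it with reduction modulo $\fl_1$ and $\fl_2$, we obtain two homomorphisms
\[s_1,s_2:U\ra\BF_3,\]
trivial on the center. Put
\[U'=\ker s_1,\quad U''=\ker s_1\cap\ker s_2,\qquad X=X_U,\quad X'=X_{U'},\quad X''=X_{U''}.\]

The three groups have the same determinant. So the geometric components of the three curves correspond bijectively, and over each component of $X$ the map $X''\ra X$ is a connected Galois cover with group $U/U''=\BF_3^2$. The components are defined over an abelian extension $H_0/L$ of exponent $2$. The quadratic character $\eta$ of $M/L$ is trivial on $\det U$, so $M\subset H_0$. The components therefore fall into two orbits under $G_M$, which we call the two \emph{halves}. The half containing $[\tau,g]$ is determined by $\eta(\det g)$. Right translation by
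\[w=\diag(1,-1)\in\GL_2(L_{\fl_1})\]
exchanges the two halves.

From now on put $E=E_a$, with its complex multiplication $[\ ]$ by $\BZ[\omega]$. The group $E[\sqrt{-3}]$ consists of the three points with $z=0$, which are rational over $K$. For a prime $\fq\nmid3$ of $L$, let $a_\fq$ be the trace of Frobenius of $E$ at $\fq$.

\begin{prop}\label{param}
There is a nonzero homomorphism $f:J(X')\ra E$, defined over $M$, such that
\[f\circ u=[\omega^{s_1(u)}]\circ f\quad(u\in U),\qquad f\circ T_\fq=a_\fq f\quad(\fq\nmid3).\]
We may choose $f$ so that it vanishes on one half of $X'$, and is not divisible by $[\sqrt{-3}]$ on any geometric component of the other half.
\end{prop}
\begin{proof}
Since $E$ has complex multiplication, it corresponds over $L$ to a cuspidal Hilbert eigenform of parallel weight $2$ and trivial central character. Let $\Pi_v$ be its local components. By the Jacquet-Langlands correspondence and the isogeny theorem,
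\[\Pi_E=\varinjlim_V\Hom_L(J(X_V),E)\otimes\BQ\]
is a $\BQ$-form of $\bigotimes_{v\nmid\infty}\Pi_v$; see \cite[\S3.2]{YZZ}. The homomorphisms defined over $M$ form $\Pi_E\otimes_\BQ K$. So we must find in each $\Pi_v$ a vector with the required behavior.

For $v\nmid3$ the representation $\Pi_v$ is unramified, by Proposition \ref{field}. Since $a\equiv\pm2\bmod9$, the curve $E$ is isomorphic over $\BQ_3$ to $E_2$, which is isogenous to the curve $y^2=x^3+1$ of conductor $36$.

This curve has reduction of type III over $\BQ_3$. Inertia acts through a cyclic group of order $4$, which is inverted by Frobenius. Hence $\Pi_{\fl_1}$ is supercuspidal of depth zero. It therefore contains a cuspidal representation of $\PGL_2(\BF_3)=S_4$. This is the irreducible representation of dimension $2$, whose restriction to $A_4$ is the sum of the two cubic characters.

Over $\BQ_3(\sqrt3)$, the substitution $x=\sqrt3\,x'-1$ gives
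\[y^2=3\sqrt3\,(x'^3-\sqrt3\,x'^2+x').\]
The cubic in parentheses has discriminant $-1$. So $\Pi_{\fl_2}$ is the twist of an unramified representation by a tame quadratic character, and it has a vector fixed by the $\fl_2$-component of $U$. This proves the first assertion.

Choose a half on which $f$ is nonzero, and replace $f$ by zero on the other half. The result still lies in $\Pi_E\otimes K$ and has the same properties. Now divide by $[\sqrt{-3}]$ as often as possible. A quotient by $[\sqrt{-3}]$ is unique when it exists, so it is again defined over $M$. The components of a half are conjugate over $M$, so $f$ ends up indivisible on each of them.
\end{proof}

We fix such an $f$, and call the half on which it is nonzero the \emph{good half}.

\subsection{Elliptic Points}
For a point $[z,g]\in X(\BC)$, the elements of $B^\times\cap gUg^{-1}$ which fix $z$ form a finite cyclic group modulo $L^\times$. Its image under $b\mapsto(s_1,s_2)(g^{-1}bg)$ is the inertia group of $X''\ra X$ at that point. Let $S$ be the set of points for which this cyclic group has order divisible by $3$. Then $X''\ra X$ is \'etale outside $S$.

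\begin{prop}\label{elliptic}
\begin{itemize}
\item[1.] The cover $X'\ra X$ is totally ramified at every point of $S$, and the cover $X''\ra X'$ is \'etale.
\item[2.] Let $C$ be a geometric component of $X$. Then $S\cap C$ is not empty. The group $G_{H_0}$ acts on it through a quotient of order prime to $3$, with at most three orbits.
\end{itemize}
\end{prop}
\begin{proof}
An element of order $3$ in $B^\times/L^\times$ generates a field isomorphic to $M$, and is represented there by $\omega^{\pm1}$. By the Skolem-Noether theorem, and because $\omega$ has reduced norm $1$,
\[S=\{[\tau,g]:\ g^{-1}\omega g\in\GL_2(\wh{\CO}_L)\}.\]
At $\fl_1$ the ring $\BZ_3[\omega]$ is a maximal order, so $g^{-1}\omega g$ is not a scalar modulo $\fl_1$. Its reduction is therefore a nontrivial unipotent element, and $s_1(g^{-1}\omega g)\neq0$. The inertia group is a cyclic subgroup of $\BF_3^2$ on which $s_1$ does not vanish. This proves the first assertion.

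The condition on $g$ says that each lattice $g_v\CO_{L,v}^2$ is stable under $\CO_{L,v}[\omega]$. This order is maximal for $v\neq\fl_2$, and has conductor $\fl_2$ for $v=\fl_2$. The lattices with a given ring of multipliers form a single orbit under $M_v^\times$. So the admissible $g$ form two double cosets
\[\wh{M}^\times g_j\GL_2(\wh{\CO}_L),\qquad j=0,1,\]
where the ring of multipliers of $g_j$ has conductor $\fl_2^j$. The index of $U$ in $\wh{L}^\times\GL_2(\wh{\CO}_L)$ is $4$, the cosets being distinguished by the determinant modulo $\fl_1\fl_2$. So for $j=1$ we get at most four double cosets $\wh{M}^\times gU$. For $j=0$ we get at most two, since the norm from $M_{\fl_2}$ is surjective on units. By (\ref{reciprocity}), $G_M$ has at most six orbits on $S$.

Right translation by $w$ preserves $S$ and exchanges the halves. So each half meets $S$, in at most three orbits. As $G_M$ permutes the components of a half transitively, with stabilizer $G_{H_0}$, the set $S\cap C$ is nonempty and has at most three orbits under $G_{H_0}$.

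Finally, every point of $S$ is fixed by $M^\times$ and by the squares in $\wh{\CO}_L[\omega]^\times$. Since $[\wh{\CO}_M^\times:\wh{\CO}_L[\omega]^\times]=4$ and the class number of $M$ is prime to $3$, the image of $G_M$ in the permutation group of $S$ has order prime to $3$.
\end{proof}

\section{Heegner Points}
\subsection{Vanishing of Eisenstein classes}
All cohomology groups of curves are taken over $\ov{\BQ}$. If $\fq\nmid3$ splits completely in $H_0$, then $T_\fq$ preserves each geometric component of $X$ and of $X'$. We call a class in the first cohomology of a component, with coefficients in $\BF_3$, \emph{Eisenstein} if $T_\fq$ acts on it by $\N\fq+1$ for all such $\fq$.

Let $\varepsilon$ be the cyclotomic character modulo $3$, let $\xi$ be a character with $\xi^2=1$, and let $\BF$ be a finite field of characteristic $3$. As $\varepsilon=\varepsilon^{-1}$, the extensions of $\xi$ by $\xi\varepsilon$ and those of $\xi\varepsilon$ by $\xi$ are both classified, over a field $k$ of characteristic $0$, by
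\[H^1(k,\BF(\varepsilon))=k^\times\otimes\BF.\]

\begin{lem}\label{local}
Let $v=\fl_1$ or $\fl_2$. Let $r$ be a two-dimensional representation of $G_{L_v}$ over a finite extension of $\BQ_3$ with residue field $\BF$. Suppose that $\det r$ is the cyclotomic character, and that the twist of $r$ by a character of order at most $2$ comes from a $3$-divisible group over $\CO_{L,v}$. Suppose also that $r$ has two lattices whose reductions are extensions of $\xi$ by $\xi\varepsilon$ and of $\xi\varepsilon$ by $\xi$, with classes $b,c\in L_v^\times\otimes\BF$.
\begin{itemize}
\item[1.] If $v=\fl_1$, then one of $b,c$ is zero and the other lies in $\BZ_3^\times\otimes\BF$.
\item[2.] If $v=\fl_2$, then either one of $b,c$ is zero, or both lie in the line $4\otimes\BF$.
\end{itemize}
\end{lem}
\begin{proof}
Twisting does not change $b$ and $c$, so we may assume that $r$ itself comes from a $3$-divisible group. Then every finite subquotient of a lattice is the generic fiber of a finite flat group scheme. Since $\xi$ and $\varepsilon$ take values in $\BF_3$, this group scheme is filtered by group schemes of order $3$. By Tate and Oort \cite{TO}, each of these has an equation $x^3=\lambda x$ with $\lambda\mid3$. It is \'etale if $\lambda$ is a unit, and multiplicative if $3/\lambda$ is a unit. Its generic fiber is unramified exactly when the valuation of $\lambda$ is even.

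Suppose first that $v=\fl_1$, or that $v=\fl_2$ and $\xi$ is unramified. Note that $\varepsilon$ is unramified at $\fl_2$. Then only \'etale and multiplicative pieces occur, so the $3$-divisible group is ordinary. By the condition on the determinant, its connected part is a stable line in $r$. This line gives a subrepresentation of the reduction of every lattice, always with the same character. Since $\varepsilon\neq1$ on $G_{L_v}$, one of the two extensions splits. The other is a flat extension of an \'etale group scheme by a multiplicative one, so its class comes from the units.

It remains to treat the case where $v=\fl_2$ and $\xi$ is ramified. Then every $\lambda$ is a uniformizer. Apply an $\BF_3$-linear form $\BF\ra\BF_3$ to $b$ or to $c$. We obtain the class $x\in L_v^\times/L_v^{\times3}$ of a subquotient of order $9$. The group $L_v^\times/L_v^{\times3}$ has basis $\sqrt3$, $1+\sqrt3$, $4$, so we may write
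\[x=(\sqrt3)^{e_0}(1+\sqrt3)^{e_1}4^{e_2},\qquad 0\leq e_j\leq2.\]
We must show that $e_0=e_1=0$.

Let $k$ be the completion of the maximal unramified extension of $\BQ_3(\sqrt[4]{3})$, with valuation $v_k$ normalized by $v_k(3)=4$. Over $\CO_k$ the quotient group scheme of order $3$ has a nonzero point. The fiber above it is a torsor under a group scheme $x^3=\lambda x$, and its generic fiber is $k[T]/(T^3-x)$. A torsor has the same discriminant ideal as its group, namely $(\lambda^3)$, which has valuation $6$. So the discriminant of $k(\sqrt[3]{x})/k$ has valuation at most $6$.

If $e_0\neq0$, then $3\nmid v_k(x)$, the ramification break of this extension is $6$, and its discriminant has valuation $14$. If $e_0=0$ and $e_1\neq0$, then $v_k(x-1)=2$, the break is $4$, and the discriminant has valuation $10$. Both cases are impossible.
\end{proof}

\begin{prop}\label{vanishing}
If $C$ is a geometric component of $X$, then $H^1(C,\BF_3)$ contains no nonzero Eisenstein class.
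\end{prop}
\begin{proof}
Suppose it contains one. As $H^1(X(\BC),\BZ)$ is torsion-free, there is a cuspidal eigenform of level $U$ whose $T_\fq$-eigenvalue is congruent to $\N\fq+1$, modulo a prime above $3$, for all $\fq\nmid3$ which split completely in $H_0$. Let $r$ be the associated $3$-adic representation of $G_L$, which occurs in the Tate module of $J(X)$, and let $\BF$ be its residue field. Then $r$ is irreducible, is unramified outside $3$, and has cyclotomic determinant.

By the Chebotarev density theorem, the reduction $\ov{r}$ is unipotent on the normal subgroup $G_{H_0}$. So its semisimplification factors through $\Gal(H_0/L)$, and equals $\xi\oplus\xi\varepsilon$ with $\xi^2=1$. By Ribet's lemma \cite[Proposition 2.1]{Ribet}, $r$ has lattices whose reductions are nonsplit extensions in either order. We get two nonzero classes
\[b,c\in\Lambda\otimes\BF,\qquad \Lambda=\{x\in L^\times/L^{\times3}:\ 3\mid\ord_v(x)\ \text{for all}\ v\nmid3\}.\]

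At $v\mid3$, the local component of the eigenform contains a vector on which $\GL_2(\CO_{L,v})$ acts through a character of the determinant of order at most $2$. So a quadratic twist of the eigenform is unramified at $v$. That twist occurs in a Shimura curve with good reduction at $v$ \cite{Carayol}. Hence Lemma \ref{local} applies at both $\fl_1$ and $\fl_2$.

We use two properties of $\Lambda$. Both are linear, so they hold for $\Lambda\otimes\BF$ as well.
\begin{itemize}
\item[(i)] If $x\in\Lambda$ is trivial at $\fl_1$ and $\fl_2$, then $x$ is trivial. Indeed $M(\sqrt[3]{x})/M$ is then unramified everywhere, and the class number of $M$ is prime to $3$.
\item[(ii)] If $x\in\Lambda$ is the class of a unit at $\fl_1$ and at $\fl_2$, then the product of its two local norms is trivial in $\BQ_3^\times/\BQ_3^{\times3}$. Indeed $\N_{L/\BQ}(x)$ is then a cube.
\end{itemize}
By Lemma \ref{local} we may name the classes so that $c$ is trivial at $\fl_1$ and $b$ is a unit class there. If $c$ is trivial at $\fl_2$, then $c=0$ by (i). If $b$ is trivial at $\fl_2$, then it is trivial at $\fl_1$ by (ii), and $b=0$ by (i). In the remaining case $c$ lies in $4\otimes\BF$ at $\fl_2$. The norm of $4$ is $16$, which is not a cube in $\BQ_3$. So (ii) shows that $c$ is trivial at $\fl_2$, and again $c=0$. Each case is a contradiction.
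\end{proof}

\subsection{The isogeny $[\sqrt{-3}]$ as a congruence cover}
Let $\nu:X''\ra X'$ be the projection.

\begin{prop}\label{cover}
There are a homomorphism $\varphi:J(X'')\ra E$ defined over $M$ and a nonzero point $Q\in E[\sqrt{-3}]$ such that
\[[\sqrt{-3}]\circ\varphi=f\circ\nu_*,\qquad \varphi(xu-x)=s_2(u)\,Q\]
for all $u\in U'$ and all points $x$ in the good half of $X''$.
\end{prop}
\begin{proof}
Let $C''\ra C'\ra C$ be corresponding geometric components in the good half. The homomorphism $f$ induces a map
\[H_1(C'(\BC),\BZ)\ra H_1(E(\BC),\BZ)/\sqrt{-3}\simeq\BF_3,\]
that is, a class $\alpha\in H^1(C',\BF_3)$. It is nonzero by the choice of $f$. It is fixed by $G_{H_0}$, because $E[\sqrt{-3}]$ is rational over $K$. It is fixed by $U/U'$, because $\omega\equiv1\bmod\sqrt{-3}$. It is Eisenstein, because $E$ has a rational point of order $3$ modulo each $\fq\nmid3$ which splits in $M$.

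Let $\kappa\in H^1(C',\BF_3)$ be the class of the \'etale cover $C''\ra C'$. It is also Eisenstein. Indeed, let $X'(\fq)$ and $X''(\fq)$ be the curves with additional Iwahori level at $\fq$. The pull-back of $X''\ra X'$ by either of the two degeneracy maps $X'(\fq)\ra X'$ is $X''(\fq)\ra X'(\fq)$, and these maps have degree $\N\fq+1$.

We claim that $\alpha=\pm\kappa$. Let $W\subset H^1(C\setminus S,\BF_3)$ be the space of classes whose pull-back extends to an Eisenstein class on $C'$. It is stable under $G_{H_0}$. Since $\omega\in H_0$, the residue map gives a $G_{H_0}$-equivariant exact sequence
\[0\ra H^1(C,\BF_3)\ra H^1(C\setminus S,\BF_3)\xrightarrow{\ \res\ }\BF_3^{S\cap C}\xrightarrow{\ \mathrm{sum}\ }\BF_3.\]
The pull-back $H^1(C,\BF_3)\ra H^1(C',\BF_3)$ commutes with the $T_\fq$, and it is injective because $C'\ra C$ is ramified. So a class in $W$ without residues is an Eisenstein class on $C$, and vanishes by Proposition \ref{vanishing}. Thus $\res$ is injective on $W$.

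By Proposition \ref{elliptic}, $G_{H_0}$ then acts on $W$ through a group of order prime to $3$. It has at most three orbits on $S\cap C$, each of cardinality prime to $3$. So the invariant functions with sum zero form a space of dimension at most $2$, and
\[\dim W^{G_{H_0}}\leq2.\]
The characters $s_1$ and $s_2$ define classes in $W^{G_{H_0}}$, whose pull-backs are $0$ and $\kappa$. They are independent because $C''$ is connected. Hence they span $W^{G_{H_0}}$.

Since $\alpha$ is fixed by $U/U'$, the \'etale cover of $C'$ which it defines is Galois over $C$, with a group of order $9$. An inertia subgroup at a point of $S$ has order $3$ and maps onto $U/U'$. So this group is $\BF_3^2$, and $\alpha$ is the pull-back of a class in $W$. Averaging over the image of $G_{H_0}$, we may take this class in $W^{G_{H_0}}$. It is then a combination of $s_1$ and $s_2$, and the claim follows.

Choose a base point on $C'$, so that $f$ gives a morphism $C'\ra E$. The pull-back of $[\sqrt{-3}]:E\ra E$ along this morphism is the cover defined by $\alpha$. By the claim it is isomorphic to $C''\ra C'$. We obtain a morphism $C''\ra E$ under which $u\in U'$ acts as translation by $s_2(u)Q$, for some nonzero $Q\in E[\sqrt{-3}]$. The induced homomorphism $\varphi$ on the Jacobian of $C''$ satisfies $[\sqrt{-3}]\circ\varphi=f\circ\nu_*$.

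Do this on every component of the good half, and put $\varphi=0$ on the other half. The homomorphism $\varphi$ is determined by $f$, so it is defined over $M$. The point $Q$ is the same for all components of the good half, since they are conjugate over $M$ and $Q\in E(K)$.
\end{proof}

\subsection{Nontriviality of Heegner points}
Write $M_{\fl_2}=\BQ_3(\sqrt3,j)$ with $j^2=-1$, and let
\[\CO_r=\CO_{L,\fl_2}+(\sqrt3)^rj\,\CO_{L,\fl_2}\]
be its order of conductor $\fl_2^r$. Choose $g_0\in\GL_2(\wh{L})$ with $g_0^{-1}\wh{\CO}_Mg_0\subset\Mat_2(\wh{\CO}_L)$. Replacing $g_0$ by $g_0w$ if necessary, we may assume that $[\tau,g_0]$ lies in the good half. Let $d=\diag(1,3)\in\GL_2(L_{\fl_2})$, put $g=g_0d$, and consider the CM points
\[x_0=[\tau,g_0],\qquad x=[\tau,g]\]
of $X''$. They lie on the same geometric component, since $3$ is a square in $L_{\fl_2}$. At $\fl_2$, the lattice defined by $g$ is at distance $2$ in the Bruhat-Tits tree from the unique vertex fixed by $M_{\fl_2}^\times$. So its ring of multipliers is $\CO_2$.

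Let $\CO_\fc=\CO_L+\fc\CO_M$ with $\fc=\fl_1\fl_2^3$, and let $H/M$ be the abelian extension with group
\[\CA=\wh{M}^\times/M^\times\wh{L}^\times\wh{\CO}_\fc^\times.\]
After conjugation by $g$ or by $g_0$, the elements of $\wh{\CO}_\fc^\times$ are scalars modulo $\fl_1\fl_2$. So $x$ and $x_0$ are defined over $H$. Let $\Delta$ be the prime-to-$3$ part of $\CA$. Consider the ideles
\[t_1=\omega\in M_{\fl_1}^\times,\qquad t_2=\frac{1+3j}{1-3j}\in M_{\fl_2}^\times,\]
and put $\sigma_1=\sigma_{t_1}$ and $\sigma_2=\sigma_{t_2}$ in $\Gal(M^\ab/M)$.

\begin{prop}\label{galois}
\begin{itemize}
\item[1.] The group $\CA$ is generated by $\Delta$, $\sigma_1$ and $\sigma_2$. The subfield of $H$ fixed by $\Delta$ and $\sigma_2$ is $M(\sqrt[3]{a})$, which has degree $3$ over $M$.
\item[2.] There are $u_1\in U$ with $s_1(u_1)\neq0$ and $u_2\in U'$ with $s_2(u_2)\neq0$ such that
\[x^{\sigma_1}=xu_1,\quad x_0^{\sigma_1}=x_0u_1,\qquad x^{\sigma_2}=xu_2,\quad x_0^{\sigma_2}=x_0.\]
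\item[3.] The automorphism $\sigma_2$ fixes every torsion point of $E$.
\end{itemize}
\end{prop}
\begin{proof}
The class number of $M$ is prime to $3$, so the $3$-part of $\CA$ is a quotient of the $3$-part of $\wh{\CO}_M^\times/\wh{\CO}_\fc^\times$. The factor of this group at $\fl_1$ has order $3$ and is generated by $t_1$. At $\fl_2$ we have $[\CO_0^\times:\CO_1^\times]=4$, while $\CO_1^\times/\CO_2^\times$ and $\CO_2^\times/\CO_3^\times$ have order $3$ and are generated by $\omega$ and $t_2$. The principal idele $\omega$ is trivial in $\CA$, so its $\fl_2$-component has the same image as $t_1^{-1}$. Hence $\Delta$, $\sigma_1$ and $\sigma_2$ generate $\CA$, and $\Delta$ and $\sigma_2$ generate a subgroup of index at most $3$.

The character $\chi_a$ of $G_M$ is unramified outside $3$ by Proposition \ref{field}. It has order $3$, since $a$ is not a cube in $M_{\fl_1}$. It is inverted by $\Gal(M/L)$, hence is trivial on $\wh{L}^\times$. It is the composite of $\N_{M/K}$ with a character of $K$ whose conductor at $3$ is $3\CO_K$, so it is trivial on $1+3\CO_{M,v}$ for $v\mid3$. Therefore $\chi_a$ factors through $\CA$ and kills $\Delta$ and $\sigma_2$. This proves the first assertion.

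For the second, put $u_i=g^{-1}t_ig$ and apply (\ref{reciprocity}). We saw in the proof of Proposition \ref{elliptic} that $s_1(u_1)\neq0$, and $g$ and $g_0$ agree at $\fl_1$. The matrix $g^{-1}(3j)g$ is integral and has square $-9$. It is not a scalar modulo $\fl_2$, because the ring of multipliers is exactly $\CO_2$. As $t_2\equiv1+6j\bmod3\CO_2$, the reduction of $u_2$ is a nontrivial unipotent element, and $s_2(u_2)\neq0$. On the other hand $g_0^{-1}t_2g_0\equiv1\bmod\fl_2$, so $\sigma_2$ fixes $x_0$.

For the third, note that $M_{\fl_2}=\BQ_3(\omega)(j)$, so $\N_{M/K}(t_2)=1$. Thus $\sigma_2$ is trivial on $K^\ab$. The curve $E$ is defined over $\BQ$ and has complex multiplication by $K$, so all its torsion points are defined over $K^\ab$.
\end{proof}

Define the Heegner point
\[R=\sum_{\delta\in\Delta}f\bigl(\nu(x)-\nu(x_0)\bigr)^\delta\in E(H).\]

\begin{thm}\label{nontrivial}
The point $R$ has infinite order. It is defined over $M(\sqrt[3]{a})$, and $R^{\sigma_1}=[\omega^{\pm1}]R$.
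\end{thm}
\begin{proof}
Put
\[y=\sum_{\delta\in\Delta}\varphi(x-x_0)^\delta\in E(H),\]
so that $[\sqrt{-3}]y=R$. By Propositions \ref{cover} and \ref{galois},
\[\varphi(x-x_0)^{\sigma_2}=\varphi(xu_2-x_0)=\varphi(x-x_0)+s_2(u_2)Q.\]
Since $\CA$ is abelian and $Q\in E(K)$, it follows that
\[y^{\sigma_2}-y=|\Delta|\,s_2(u_2)\,Q\neq O.\]
But $\sigma_2$ fixes all torsion points. So $y$ has infinite order, and so has $R$.

As $[\sqrt{-3}]Q=O$, the point $R$ is fixed by $\sigma_2$ as well as by $\Delta$. Finally $R^{\sigma_1}=[\omega^{s_1(u_1)}]R$, by Propositions \ref{param} and \ref{galois}.
\end{proof}

\section{The Gross-Zagier Formula}
\subsection{The analytic rank}
We use two known results. The first is the theorem of Gross-Zagier and Kolyvagin over totally real fields \cite[Theorem A]{Zhang}. For the Euler system argument in a generality which includes curves with complex multiplication, see \cite{Nek}.

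\begin{thm}\label{GZK}
Let $k$ be a totally real field of odd degree, and let $A/k$ be an elliptic curve attached to a Hilbert newform. If $\ord_{s=1}L(s,A/k)\leq1$, then $\rk A(k)=\ord_{s=1}L(s,A/k)$ and $\Sha(A/k)$ is finite.
\end{thm}

The second is the Gross-Zagier formula on Shimura curves. Using the Hodge class as base point, an element $f_1\in\Pi_E$ can be evaluated at a point of the Shimura curve, with value in $E(\ov{\BQ})\otimes\BQ$. Let $\chi$ be a character of finite order of $\Gal(M^\ab/M)$ which is trivial on $\wh{L}^\times$, and put
\[P_\chi(f_1)=\int_{\Gal(M^\ab/M)}f_1([\tau,1])^\sigma\otimes\chi(\sigma)\,d\sigma\in E(M^\ab)\otimes\BC.\]
By \cite[Theorem 1.2]{YZZ}, for all $f_1,f_2\in\Pi_E$ the N\'eron-Tate pairing satisfies
\begin{equation}\label{GZ}
\langle P_\chi(f_1),P_{\chi^{-1}}(f_2)\rangle
=\frac{\zeta_L(2)\,L'(1/2,\Pi_E,\chi)}{4L(1,\eta)^2L(1,\Pi_E,\mathrm{ad})}\,\CB(f_1,f_2).
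\end{equation}
Here the $L$-functions are complete, and $\CB$ is a product of normalized local toric integrals. We shall not need its value.

\begin{prop}\label{order}
We have $\ord_{s=1}L(s,E_{a^2}/L)=1$.
\end{prop}
\begin{proof}
Take $\chi=\chi_a$. Since $\chi$ is inverted by $\Gal(M/L)$, the finite part of $L(s-1/2,\Pi_E,\chi)$ is
\begin{equation}\label{product}
L(s,E_{a^2}/L)\cdot L(s,E_1/L).
\end{equation}
By Theorem \ref{nontrivial}, the point $R$ gives a point of infinite order over $M$ on one of the two cubic twists $E_{a^2}$ and $E_1$ of $E$. The rank of either curve over $M$ is twice its rank over $L$. So (\ref{product}) vanishes at $s=1$, by Theorem \ref{GZK}.

Write $f=f'+[\omega]f''$ with $f',f''\in\Pi_E$, and put $\phi'=gf'-g_0f'$ and $\phi''=gf''-g_0f''$. In $E(H)\otimes\BQ$ we have
\[R=\sum_{\delta\in\Delta}\phi'([\tau,1])^\delta+[\omega]\sum_{\delta\in\Delta}\phi''([\tau,1])^\delta.\]
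Let $e\in\BQ[\CA]$ be the sum of the idempotents of $\chi$ and $\chi^{-1}$. It commutes with $[\omega]$, and $eR=R\neq0$ by Theorem \ref{nontrivial}. So $e$ does not kill $\phi([\tau,1])$, for $\phi$ one of $\phi'$ and $\phi''$. The elements $P_\chi(\phi)$ and $P_{\chi^{-1}}(\phi)$ are complex conjugate, so both are nonzero and their height pairing is positive. By (\ref{GZ}), the zero of (\ref{product}) at $s=1$ is simple.

It remains to see that $E_1$ has root number $+1$ over $L$. It has good reduction outside $3$, and the algebras $L$ and $\BQ\times\BQ(\sqrt3)$ have the same completions at $3$ and at infinity. Hence
\[\epsilon(E_1/L)=\epsilon(E_1/\BQ)\,\epsilon(E_1/\BQ(\sqrt3))=\epsilon(E_1^{(3)}/\BQ),\]
where $E_1^{(D)}$ denotes the quadratic twist by $D$. By complex multiplication, $E_1^{(3)}$ is isogenous to $E_1^{(-1)}$. As $E_1$ has conductor $27$ and root number $+1$, the root number of $E_1^{(-1)}$ is $\chi_{-4}(-27)=+1$, where $\chi_{-4}$ is the character of $\BQ(i)/\BQ$.
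\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Proposition \ref{order} and Theorem \ref{GZK}, the group $E_{a^2}(L)$ has rank one and $\Sha(E_{a^2}/L)$ is finite. By Proposition \ref{transfer}, the group $\Sha(E_n/F)$ is then finite, and
\[\rk E_{a^2}(\BQ)+\rk E_n(F)=1,\qquad \ord_{s=1}L(s,E_{a^2}/\BQ)+\ord_{s=1}L(s,E_n/F)=1.\]
Now $a^2$ is $p$ or $p^2$ times a cube, and $p\equiv2,5\bmod9$. So $E_{a^2}(\BQ)$ is finite, by the classical descent of Euler, P\'epin and Sylvester (see \cite{Satge86}). By Theorem \ref{GZK} over $\BQ$, the function $L(s,E_{a^2}/\BQ)$ cannot have a simple zero at $s=1$. The theorem follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem \ref{main}]
We have $1+i=1^3+(-i)^3$. Any other Gaussian prime $\pi\equiv1+i\bmod9$ lies above a split prime $p\equiv2\bmod9$, and we take $n=\pi$. A Gaussian prime $\pi\equiv4+4i\bmod9$ lies above a split prime $p\equiv5\bmod9$, and we take $n=\pi^2$, so that $n\ov{n}\equiv-2\bmod9$. In both cases $\pi/\ov{\pi}\equiv i\bmod9$. Both $i$ and the elements of $1+9\BZ_3[i]$ are $3$-adic cubes, so (\ref{hyp}) holds and Theorem \ref{general} applies.
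\end{proof}

\subsection{The Birch and Swinnerton-Dyer conjecture over CM fields}\label{CMfields}

\begin{proof}[Proof of Theorem \ref{GZK-CM}]
Let $L/F_0$ be the cubic extension of Proposition \ref{transfer}. Both $F_0$ and $L$ are totally real of odd degree, and $E'$ is modular over them because it has complex multiplication. Put $r=\ord_{s=1}L(s,E_n/F)$. Since
\[L(s,E'/L)=L(s,E'/F_0)\cdot L(s,E_n/F)\]
and $L(1,E'/F_0)\neq0$, the left side vanishes to order $r\leq1$. By Theorem \ref{GZK}, the group $E'(L)$ has rank $r$, the group $E'(F_0)$ is finite, and $\Sha(E'/L)$ is finite. The isogeny of Proposition \ref{transfer} now gives the result.
\end{proof}

For the primes considered in this paper the nonvanishing hypothesis is automatic, with no condition at $3$ or on the class number.

\begin{coro}
Let $F\neq K$ be an imaginary quadratic field, and let $\fp$ be a prime of $F$ above an odd split prime $p\equiv2,5\bmod9$. Let $n$ generate $\fp^m$, where $3\nmid m$. If $\ord_{s=1}L(s,E_n/F)\leq1$, then this order is the rank of $E_n(F)$, and $\Sha(E_n/F)$ is finite.
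\end{coro}
\begin{proof}
The $3^\infty$-Selmer groups of $E_p$ and $E_{p^2}$ over $\BQ$ are finite \cite{Satge86}. For an elliptic curve over $\BQ$ with complex multiplication, this implies that the central $L$-value is nonzero \cite[Theorem 1.1]{BT0}. Apply Theorem \ref{GZK-CM} with $E'=E_{a^2}$.
\end{proof}

\end{document}
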